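\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\gap}{gap}
\def \R {\mathbb{R}}
\def \F {\mathbb{F}}
\def \Prob {\mathbb{P}}
\def \T {\mathcal{T}}
\def \HS {\mathrm{HS}}
\def \eps {\varepsilon}
\newcommand{\ip}[1]{\langle#1\rangle}

\begin{document}
\title{Pseudorandom unitaries with a constant number of Hadamard transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ji, Liu and Song conjectured that a constant number of Hadamard transforms, alternating with pseudorandom diagonal matrices, form a pseudorandom unitary. We prove this conjecture, also for adversaries who may query the inverse, the transpose and the conjugate. More generally, we show that with six transforms the expectation of every nonnegative polynomial of degree at most $N^c$, where $N$ is the dimension, matches its Haar value up to a factor $1+o(1)$. With $O(1/\delta)$ transforms the degree may be $N^{1/2-\delta}$. The number six and the exponent $1/2$ are both optimal. We also prove that three transforms, but not two, reproduce the collision probabilities of cross-polytope hashing. The proofs rest on replacing random signs or phases by Gaussian variables.
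\end{abstract}

\maketitle

\section{Introduction}

The standard model of a random rotation is a matrix $V$ drawn from the Haar measure on $O(N)$ or $U(N)$. Such a matrix has about $N^2$ parameters, which makes it expensive to store and to apply. A common substitute is
\begin{equation}\label{eq:model}
U = D_r H D_{r-1} H \cdots D_1 H D_0 .
\end{equation}
Here $N=2^n$, coordinates are indexed by $\F_2^n$, the matrix $H_{ij}=N^{-1/2}(-1)^{i\cdot j}$ is the Hadamard transform, and $D_0,\dots,D_r$ are independent diagonal matrices of random signs or phases. It can be applied in time $O(rN\log N)$. If the diagonals are generated by a pseudorandom function, a quantum computer can apply it in time polynomial in $r$ and $n$.

An efficiently implementable random unitary is called \emph{pseudorandom} if no polynomial time quantum algorithm with oracle access to it can distinguish it from $V$ with non-negligible advantage. Ji, Liu and Song \cite{JLS} introduced this notion in 2018. They conjectured that products of the form \eqref{eq:model} are pseudorandom for some constant $r$.

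Pseudorandom unitaries have since been built in other ways. Metger et al.\ \cite{MPSY} and Chen et al.\ \cite{CDX} obtain security against non-adaptive queries. Ma and Huang \cite{MH} obtain security against adaptive queries, including queries to the inverse, and Schuster et al.\ \cite{SML} also allow the transpose and the conjugate. These constructions use further ingredients, such as random permutations or random Clifford unitaries. For the product \eqref{eq:model} itself, Nakata et al.\ \cite{NHKW} show that the moments of order $t$ are close to those of $V$ when $r$ grows linearly with $t$ and $t!$ is small compared with $\sqrt N$. The conjecture asks for a single $r$ that works for every $t$ polynomial in $n$, and to our knowledge it has remained open.

The same matrices appear in randomized algorithms, following Ailon and Chazelle \cite{AC}. Andoni et al.\ \cite{AILRS} use $HD_3HD_2HD_1$ in place of $V$ in cross-polytope hashing. They observe experimentally that three transforms behave like a true rotation while two do not, and they leave this without proof. Kennedy and Ward \cite{KW} analyze a different scheme that retains a dense Gaussian matrix, and Choromanski et al.\ \cite{Triple} give comparisons with additive error. Recent work treats the distribution of coordinates and quantization \cite{ZM,BKM}, subspace embeddings \cite{Yang} and dimension reduction \cite{SX}.

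\medskip

Sparse vectors are the obstacle in both problems. The Hadamard transform maps the indicator of a subspace of $\F_2^n$ with $\sqrt N$ elements to another such indicator. On this vector only $\sqrt N$ of the $N$ random signs have any effect.

Ai, Lapanowski, Plan and Vershynin \cite{ALPV} met a similar obstacle in one-bit compressed sensing. Their idea is to replace signs by Gaussian variables in an expectation that involves two vectors $x$ and $z$. The cost is governed by how spiky \emph{one} of them is, namely by $\|x\|_\infty$, and it is uniform in the other. For hashing, we carry that comparison over to the product \eqref{eq:model}, using their Lindeberg argument with multiplicative in place of additive errors. For the conjecture of Ji, Liu and Song we prove a bound for tensors that loosely resembles theirs, with repeated indices in the role of large coordinates.

\subsection{Main Results}

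We treat two models at once. In the \emph{real model}, the diagonal entries of the $D_j$ are independent symmetric signs and $G=O(N)$. In the \emph{complex model}, they are independent uniform $N$-th roots of unity, as in \cite{JLS}, and $G=U(N)$. In both models $V$ is Haar distributed on $G$. A \emph{polynomial} on $G$ is a polynomial, with complex coefficients, in the matrix entries and their conjugates.

\begin{theorem}[Comparison with Haar measure]\label{thm:main}
There is an absolute constant $C$ for which the following holds in either model. Let $U$ be as in \eqref{eq:model}, let $t\ge1$ be an integer, and suppose that
\begin{equation}\label{eq:eps}
\eps := (Ct)^C N^2\Big(\frac{Ct^2}{N}\Big)^{(r-1)/2}\le 1 .
\end{equation}
Then every polynomial $P$ of degree at most $t$ satisfies
\[
|\E P(U)-\E P(V)|\le \eps\, \E|P(V)| .
\]
\end{theorem}

Throughout, $C$ and $c$ stand for positive absolute constants whose values may change between occurrences. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}.

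For $r=6$ the error is at most $(Ct)^C/\sqrt N$. For large $N$ it is at most $1/N$ in each of the regimes
\[
t\le N^{1/2-\delta},\quad r\ge C/\delta \qquad\text{and}\qquad t\le c\sqrt N,\quad r\ge C\log N .
\]
When $P\ge0$, the conclusion reads $\E P(U)=(1\pm\eps)\E P(V)$, however small the right-hand side is. In the language of quantum information, $U$ is an approximate design of order $\lfloor t/2\rfloor$ with relative error $\eps$. Acceptance probabilities of quantum algorithms are nonnegative polynomials, so we obtain the conjecture.

\begin{corollary}[The conjecture of Ji, Liu and Song]\label{cor:jls}
Let $f_\kappa:\F_2^n\to\{0,\dots,N-1\}$ be a pseudorandom function family that is secure against quantum queries, and let $T_\kappa=\diag(e^{2\pi i f_\kappa(x)/N})$. For independent random keys $\kappa_1,\dots,\kappa_7$, the product
\[
T_{\kappa_7}H\,T_{\kappa_6}H\cdots T_{\kappa_1}H
\]
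is a pseudorandom unitary. This remains true if the adversary may adaptively query the unitary, its inverse, its transpose, its conjugate, and their controlled versions.
\end{corollary}

Fewer transforms are needed for hashing. For $z\in\R^N$, let $h(z)$ be the vertex $\pm e_i$ of the cross-polytope that is nearest to $z$, with ties broken by any fixed rule. For a random orthogonal matrix $R$ and unit vectors $x,y$, the collision probability is
\[
p_R(x,y)=\Prob\{h(Rx)=h(Ry)\}.
\]
By \cite[Theorem 1]{AILRS}, if $\|x-y\|_2=\tau\in(0,2)$ then
\begin{equation}\label{eq:ailrs}
\log\frac1{p_V(x,y)}=\frac{\tau^2}{4-\tau^2}\log N+O_\tau(\log\log N).
\end{equation}
These probabilities are polynomially small, so a multiplicative comparison is again the relevant one.

\begin{theorem}[Hashing with three transforms]\label{thm:lsh}
In the real model, let $R=HD_3HD_2HD_1$. For each $\delta>0$ there is $N_0$ such that for all $N\ge N_0$ and all unit vectors $x,y$ with $\ip{x,y}\ge-1+\delta$,
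\[
|p_R(x,y)-p_V(x,y)|\le N^{-1/7}\,p_V(x,y).
\]
In particular, \eqref{eq:ailrs} holds with $R$ in place of $V$.
\end{theorem}

Theorem~\ref{thm:lsh} is proved in Section~\ref{sec:lsh}.

\medskip

Finally, both theorems are sharp. For fixed $r$ and $t\ge4$, the rate $N^{(5-r)/2}$ in \eqref{eq:eps} cannot be improved, so the error does not tend to zero with five transforms. For fixed $r$, the conclusion of Theorem~\ref{thm:main} fails at degree $Cr\sqrt N$. With two transforms, even the exponent in \eqref{eq:ailrs} is wrong. These statements are Propositions~\ref{prop:sharp} and~\ref{prop:two} in the appendix.

\section{General proof structure}

Here we reduce Theorem~\ref{thm:main} to a bound on the expected action of $U$ on traceless tensors. The reduction applies to any random element of $G$. It combines the Plancherel argument of Diaconis and Shahshahani \cite{DS} with hypercontractivity, in the spirit of the level inequalities of Ellis et al.\ \cite{EKLM}. We write $\|Q\|_q=(\E|Q(V)|^q)^{1/q}$ and assume that $N\ge4$.

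\begin{proposition}[Hypercontractivity]\label{prop:hyper}
There is an absolute constant $C_1$ such that every polynomial $Q$ of degree at most $k\le N$ satisfies
\[
\|Q\|_q\le \sqrt2\,q^{C_1k}\|Q\|_2,\qquad q\ge2 .
\]
\end{proposition}

This is a standard consequence of the logarithmic Sobolev inequality. We derive it in Section~\ref{sec:hyper}.

A \emph{tensor representation of order $k$} is the action of $M\in G$ on $(\mathbb C^N)^{\otimes k}$ given by
\[
\rho(M)=M^{\otimes k}\quad\text{(real model)},\qquad
\rho(M)=M^{\otimes a}\otimes\overline M^{\otimes(k-a)},\ 0\le a\le k\quad\text{(complex model)}.
\]
We view a tensor as a function $\psi(x)$ of a \emph{word} $x=(x_1,\dots,x_k)$ with letters in $\F_2^n$. In the real model every pair of positions $\{i,j\}$ is called \emph{admissible}. In the complex model the admissible pairs are those with $i\le a<j$. The \emph{contraction} over $\{i,j\}$ sets $x_i=x_j$ and sums over the common value. For an admissible pair it intertwines $\rho$ with a tensor representation of order $k-2$. A tensor is \emph{traceless} if all its admissible contractions vanish. The traceless tensors form an invariant subspace $\T_\rho$.

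\begin{lemma}\label{lem:general}
Let $U$ be a random element of $G$ and let $1\le t\le N$. Define
\begin{equation}\label{eq:alpha}
\alpha_k^2=\sum_{\rho}\big\|\E\rho(U)|_{\T_\rho}\big\|_{\HS}^2,
\end{equation}
where the sum runs over the tensor representations of order $k$. Then every polynomial $P$ of degree at most $t$ satisfies
\[
|\E P(U)-\E P(V)|\le C\|P\|_1\sum_{k=1}^t(2t)^{C_1k}N^{k/2}\alpha_k .
\]
\end{lemma}

\begin{proof}
Say that an irreducible unitary representation $\lambda$ of $G$ has \emph{level} $k$ if $k$ is the least order of a tensor representation $\rho$ that contains it. Its dimension $d_\lambda$ is then at most $N^k$. The orthogonal complement of $\T_\rho$ is spanned by the images of the adjoints of the contractions, so all its irreducible components have level at most $k-2$. Hence $\lambda$ occurs in $\T_\rho$. Put
\begin{equation}\label{eq:phi}
\phi_k(M)=\sum_{\lambda\text{ of level }k}d_\lambda\tr\big(\lambda(M)^*\,\E\lambda(U)\big).
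\end{equation}
This is a polynomial of degree at most $k$, and $\phi_0=1$. By the Schur orthogonality relations,
\begin{equation}\label{eq:plancherel}
\|\phi_k\|_2^2=\sum_{\lambda\text{ of level }k}d_\lambda\|\E\lambda(U)\|_{\HS}^2\le N^k\alpha_k^2 .
\end{equation}
The polynomial $P$ is a linear combination of matrix coefficients of representations of level at most $t$. The same relations therefore give
\begin{equation}\label{eq:expansion}
\E P(U)-\E P(V)=\sum_{k=1}^t\E P(V)\phi_k(V).
\end{equation}

We apply H\"older's inequality with the exponent $q=2t$ and its conjugate $q'$. Proposition~\ref{prop:hyper} gives $\|P\|_4\le C^t\|P\|_2$. Since $\|P\|_2\le\|P\|_1^{1/3}\|P\|_4^{2/3}$, it follows that $\|P\|_2\le C^{2t}\|P\|_1$, and so
\[
\|P\|_{q'}\le\|P\|_1^{1-1/t}\|P\|_2^{1/t}\le C^2\|P\|_1 .
\]
Proposition~\ref{prop:hyper} and \eqref{eq:plancherel} also give $\|\phi_k\|_q\le\sqrt2(2t)^{C_1k}N^{k/2}\alpha_k$. Substituting both bounds in \eqref{eq:expansion} proves the lemma.
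\end{proof}

To offset the factor $N^{k/2}$ with a constant number of transforms, each transform has to gain a factor $N^{-ck}$ at order $k$. A spectral gap that is uniform in $k$, as in \cite{NHKW}, gains only $N^{-c}$.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Our task is to bound $\alpha_k$ in \eqref{eq:alpha}. Fix a tensor representation $\rho$ of order $k<N$ and write $\T=\T_\rho$. A \emph{pairing} is a partition of $\{1,\dots,k\}$ into admissible pairs. We write $x\sim\sigma$ if the word $x$ is constant on each pair of the pairing $\sigma$, and we set
\[
w(x)=\#\{\sigma: x\sim\sigma\},\qquad \Omega=\{x:w(x)>0\}.
\]
The matrix $\Pi=\E\rho(D_0)$ is diagonal, and its entry at $x$ is $\mathbf 1_\Omega(x)$. In the complex model this uses $k<N$. If the entries of $D_0$ were standard real or complex Gaussian variables instead, Wick's formula would give the entry $w(x)$. The two agree when no letter occurs more than twice, and $w(x)$ is our measure of the spikiness of $x$.

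By independence,
\begin{equation}\label{eq:power}
\E\rho(U)=A^r,\qquad\text{where}\quad A=\Pi H^{\otimes k}\Pi .
\end{equation}
The operators $\Pi$ and $H^{\otimes k}=\rho(H)$ both preserve $\T$. If $k$ is odd, or if $a\ne k/2$ in the complex model, there are no pairings and $A=0$. So at most one $\rho$ contributes to \eqref{eq:alpha}.

\begin{proposition}[Expectation]\label{prop:key}
Let $k$ be even, with $2\le k\le\sqrt N/2$, and let $C_0=4e^{10}$. Then
\[
\|A|_\T\|\le\Big(\frac{C_0k^2}{N}\Big)^{k/8}.
\]
If $k=2$ then $A|_\T=0$.
\end{proposition}

We first deduce the theorem and its corollary.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Condition \eqref{eq:eps} forces $Ct^2\le N$, so we may assume that $t\le\sqrt N/2$. There are at most $k^{k/2}$ pairings, and hence $|\Omega|\le(kN)^{k/2}$. All entries of $H^{\otimes k}$ have modulus $N^{-k/2}$, so $\|A\|_{\HS}=|\Omega|N^{-k/2}\le k^{k/2}$. By \eqref{eq:power} and Proposition~\ref{prop:key}, for $k\le t$ we have
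\[
\alpha_k\le\|A\|_{\HS}\,\|A|_\T\|^{r-1}\le t^{k/2}\Big(\frac{C_0t^2}{N}\Big)^{(r-1)k/8},
\]
and $\alpha_k=0$ if $k\le3$. The sum in Lemma~\ref{lem:general} is thus at most $\sum_{k\ge4}\eta^k$, where
\[
\eta=(2t)^{C_1}(tN)^{1/2}\Big(\frac{C_0t^2}{N}\Big)^{(r-1)/8}.
\]
If the constant $C$ in \eqref{eq:eps} is large enough, then $\eta^4\le\eps/C$ and $\eta\le1/2$. The sum is then at most $2\eps/C$, which absorbs the constant of Lemma~\ref{lem:general}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:jls}]
Suppose that the adversary makes $m=\operatorname{poly}(n)$ queries. Each can be simulated with a bounded number of quantum queries to the $f_{\kappa_j}$. Replace these seven functions, one at a time, by uniformly random functions. Each replacement changes the acceptance probability negligibly, because the functions already replaced can be simulated efficiently by $O(m)$-wise independent ones \cite{Zhandry}.

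The oracle is now $UH$, where $U$ is as in \eqref{eq:model} with $r=6$. Defer all measurements to the end. With the oracle $MH$, each amplitude of the final state is a polynomial in $M$ of degree at most $m$. So the acceptance probability is a polynomial of degree at most $2m$, with values in $[0,1]$ on $G$. Since $VH$ is Haar distributed, Theorem~\ref{thm:main} bounds the advantage by $(Cm)^C2^{-n/2}$.
\end{proof}

Proposition~\ref{prop:key} follows from two lemmas. In each of them, one of the two diagonal matrices hidden in $A$ is replaced by a Gaussian one. For a pairing $\sigma$, let
\[
\partial_\sigma x=(x_i+x_j)_{\{i,j\}\in\sigma}\in(\F_2^n)^{k/2},
\]
and define the symmetric kernel
\[
K(x,y)=\#\{\sigma:\ \partial_\sigma x=\partial_\sigma y,\text{ and no entry of }\partial_\sigma x\text{ is zero}\}.
\]
The first lemma uses tracelessness to discard zero entries. Traceless tensors serve a similar purpose in the work of Magee and de la Salle on words in Haar unitaries \cite{MS}.

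\begin{lemma}\label{lem:first}
If $\psi\in\T$, then
\[
\|\Pi H^{\otimes k}\psi\|_2^2\le N^{-k/2}\sum_{x,y}K(x,y)|\psi(x)||\psi(y)|.
\]
\end{lemma}

\begin{proof}
Write $\widehat\psi=H^{\otimes k}\psi$. Since $\mathbf 1_\Omega\le w$,
\[
\|\Pi\widehat\psi\|_2^2\le\sum_zw(z)|\widehat\psi(z)|^2=\sum_\sigma\sum_{z\sim\sigma}|\widehat\psi(z)|^2 .
\]
Fix $\sigma$ and let $\psi_\sigma(d)=\sum_{x:\,\partial_\sigma x=d}\psi(x)$. A word $z\sim\sigma$ is given by the list $\zeta\in(\F_2^n)^{k/2}$ of its values on the pairs, and
\[
\widehat\psi(z)=N^{-k/2}\sum_d(-1)^{\zeta\cdot d}\psi_\sigma(d).
\]
Parseval's identity on $(\F_2^n)^{k/2}$ yields
\[
\sum_{z\sim\sigma}|\widehat\psi(z)|^2=N^{-k/2}\sum_d|\psi_\sigma(d)|^2 .
\]
If the entry of $d$ at a pair $\{i,j\}$ is zero, then $\psi_\sigma(d)$ is a sum of entries of the contraction of $\psi$ over $\{i,j\}$, and so it vanishes. We expand the remaining squares and sum over $\sigma$.
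\end{proof}

In the second lemma the word $y$ carries the Gaussian weight. As in \cite{ALPV}, the bound depends only on the spikiness of the other argument.

\begin{lemma}\label{lem:second}
Let $k\le\sqrt N/2$ and $x\in\Omega$. Then
\[
\sum_yK(x,y)\,w(y)\le(C_0k^2N)^{k/4}\,w(x).
\]
If $k=2$, the left-hand side is zero.
\end{lemma}

\begin{proof}
The left-hand side counts the triples $(\sigma,\pi,y)$ in which $\sigma$ and $\pi$ are pairings, $\partial_\sigma x$ has no zero entry, and
\[
y_i+y_j=x_i+x_j\ \text{ for }\{i,j\}\in\sigma,\qquad y_i+y_j=0\ \text{ for }\{i,j\}\in\pi .
\]
The two pairings split $\{1,\dots,k\}$ into cycles whose edges are marked alternately by $\sigma$ and by $\pi$. On a cycle $\gamma$ the equations have $N$ solutions if $\sum_{i\in\gamma}x_i=0$, and none otherwise. A cycle of length two is a pair of $\sigma$, so its sum is not zero.

Call an alternately marked cycle $\gamma$ \emph{balanced} if its length $|\gamma|$ is at least four and $\sum_{i\in\gamma}x_i=0$. The marked cycles determine $\sigma$ and $\pi$. Therefore
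\begin{equation}\label{eq:cycles}
\sum_yK(x,y)w(y)\le\sum_\Gamma N^{|\Gamma|},
\end{equation}
where $\Gamma$ runs over the collections of disjoint balanced cycles that cover $\{1,\dots,k\}$. For $k=2$ there are no such collections.

Let $\mu_i$ be the number of positions $j$ with $x_j=x_i$. A letter that occurs $\mu$ times contributes to $w(x)$ the factor $(\mu-1)!!$ in the real model and $(\mu/2)!$ in the complex model. Both are at least $(\mu/2e)^{\mu/2}$. Writing $\mu_\gamma=\min_{i\in\gamma}\mu_i$, we get for every $\Gamma$ that
\begin{equation}\label{eq:spiky}
w(x)\ge(2e)^{-k/2}\prod_{i=1}^k\mu_i^{1/2}\ge(2e)^{-k/2}\prod_{\gamma\in\Gamma}\mu_\gamma .
\end{equation}

Next we claim that
\begin{equation}\label{eq:count}
\sum_{\gamma\text{ balanced},\ |\gamma|=l}\frac1{\mu_\gamma}\le k^{l-1}.
\end{equation}
List the vertices of $\gamma$ as $i_1,\dots,i_l$, starting from a vertex with $\mu_{i_1}=\mu_\gamma$ and leaving it along the edge marked $\sigma$. This list determines $\gamma$. There are at most $k^{l-1}$ choices of $i_2,\dots,i_l$, and they force the letter $x_{i_1}=x_{i_2}+\dots+x_{i_l}$. The sum of $1/\mu_{i_1}$ over the positions that carry this letter is at most one. This proves \eqref{eq:count}.

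Now put $s=(k^2N)^{-1/4}$, so that $Nk^3s^4=k$ and $(ks)^2=k/\sqrt N\le1/2$. The lengths of the cycles in $\Gamma$ add up to $k$. Hence, by \eqref{eq:count},
\[
s^k\sum_\Gamma\prod_{\gamma\in\Gamma}\frac N{\mu_\gamma}
\le\prod_{\gamma\text{ balanced}}\Big(1+\frac{Ns^{|\gamma|}}{\mu_\gamma}\Big)
\le\exp\Big(\sum_{l=4,6,\dots}Nk^{l-1}s^l\Big)\le e^{2k}.
\]
Together with \eqref{eq:spiky}, this bounds \eqref{eq:cycles} by $(2e)^{k/2}e^{2k}(k^2N)^{k/4}w(x)$, as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Let $\psi\in\T$. Replacing $\psi$ by $\Pi\psi$, which is again traceless, we may assume that $\psi$ is supported on $\Omega$. For $x,y\in\Omega$,
\[
2|\psi(x)||\psi(y)|\le|\psi(x)|^2\frac{w(y)}{w(x)}+|\psi(y)|^2\frac{w(x)}{w(y)} .
\]
Since $K$ is symmetric, Lemmas~\ref{lem:first} and~\ref{lem:second} give
\[
\|A\psi\|_2^2\le N^{-k/2}\sum_{x\in\Omega}\frac{|\psi(x)|^2}{w(x)}\sum_yK(x,y)w(y)\le\Big(\frac{C_0k^2}{N}\Big)^{k/4}\|\psi\|_2^2 .
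\]
For $k=2$ the middle expression is zero.
\end{proof}

\subsection{Hypercontractivity: Proof of Proposition~\ref{prop:hyper}}\label{sec:hyper}

We use two known results. First, the groups $SO(N)$ and $U(N)$, with the Hilbert--Schmidt metric and Haar measure, satisfy the logarithmic Sobolev inequality
\[
\operatorname{Ent}(f^2)\le\frac{2C}{N}\E|\nabla f|^2
\]
with an absolute constant $C$ \cite[Theorem 5.16]{Meckes}. Second, by Gross's theorem \cite{Gross}, this inequality implies that the heat semigroup satisfies
\begin{equation}\label{eq:gross}
\|e^{s\Delta}f\|_q\le\|f\|_2\qquad\text{whenever}\quad q-1\le e^{2sN/C}.
\end{equation}

Let $(X_b)$ be an orthonormal basis of the Lie algebra. On the matrix coefficients of a tensor representation $\rho$ of order $k$, the operator $-\Delta$ acts through the positive semidefinite matrix $-\sum_bd\rho(X_b)^2$. This matrix is a sum of $k$ terms that act on one tensor factor and $k(k-1)$ terms that act on two. The former equal $NI$ for $U(N)$ and $\frac{N-1}2I$ for $SO(N)$. The latter equal $S$ or $-J$ for $U(N)$, and $(S-J)/2$ for $SO(N)$. Here $S$ swaps the two factors, and $J=vv^*$ with $v=\sum_ie_i\otimes e_i$. Each term of the second kind is at most $I$. So a polynomial $Q$ of degree at most $k\le N$ is a sum of eigenfunctions of $-\Delta$ with eigenvalues at most $kN+k^2\le2kN$.

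Applying \eqref{eq:gross} to $f=e^{-s\Delta}Q$ with $s=C\log q/(2N)$, we get $\|Q\|_q\le q^{Ck}\|Q\|_2$ on $SO(N)$ and on $U(N)$. On $O(N)$ we apply this bound to each of the two cosets of $SO(N)$, which costs a factor of at most $\sqrt2$. \qed

\section{Proof of Theorem~\ref{thm:lsh}}\label{sec:lsh}

The comparison we need is a multiplicative version of the Lindeberg estimate in \cite{ALPV}. Call a smooth function $\Phi:\R^m\to(0,\infty)$ \emph{$B$-regular} if
\[
\sum_{i_1,\dots,i_l}|\partial_{i_1}\cdots\partial_{i_l}\Phi|\le B^l\,\Phi\qquad\text{for }l=1,2,3,4.
\]

\begin{lemma}[Multiplicative Lindeberg replacement]\label{lem:lindeberg}
Let $\Phi$ be $B$-regular.
\begin{enumerate}
\item[(i)] Let $\epsilon_j$ be independent symmetric signs and let $g_j$ be independent standard normal variables. If the vectors $b_j\in\R^m$ satisfy $B\|b_j\|_\infty\le1$, then
\[
\Big|\log\E\Phi\Big(\sum_j\epsilon_jb_j\Big)-\log\E\Phi\Big(\sum_jg_jb_j\Big)\Big|\le CB^4\sum_j\|b_j\|_\infty^4 .
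\]
\item[(ii)] If $W'$ and $W''$ are centered Gaussian vectors whose covariance matrices differ by at most $\theta$ in each entry, then $|\log\E\Phi(W')-\log\E\Phi(W'')|\le B^2\theta/2$.
\end{enumerate}
\end{lemma}

The lemma is proved in the appendix. We apply it to a soft maximum, as is done for additive errors in \cite{Chatterjee,CCK}. The use of the first two transforms to flatten and decorrelate is also known; see \cite{AC,BKM}.

\begin{proof}[Proof of Theorem~\ref{thm:lsh}]
Set $L=\log N$, $\beta=N^{1/6}$ and $\gamma=L^2/\beta$. We call a quantity \emph{negligible} if it is $O(e^{-cL^2})$.

\smallskip
\emph{Flattening.} Let $x'=HD_1x$, $y'=HD_1y$, $u=HD_2x'$ and $v=HD_2y'$. By Hoeffding's inequality, all four vectors have sup norm at most $L/\sqrt N$, except with negligible probability. If $\epsilon_i$ are the signs in $D_2$, then for $a\ne0$,
\begin{equation}\label{eq:cov}
\sum_j(-1)^{a\cdot j}u_jv_j=\sum_{\{i,i+a\}}\epsilon_i\epsilon_{i+a}\,(x'_iy'_{i+a}+x'_{i+a}y'_i).
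\end{equation}
The signs $\epsilon_i\epsilon_{i+a}$ are independent, and the squares of their coefficients add up to at most $2L^2/N$. So, except with negligible probability, \eqref{eq:cov} is at most $L^2/\sqrt N$ in modulus for all $a\ne0$. The same holds for the pairs $(u,u)$ and $(v,v)$. Fix $D_1$ and $D_2$ with all these properties.

Let $\chi_j=((-1)^{i\cdot j})_i$ and $b_j=(u_j\chi_j,v_j\chi_j)\in\R^{2N}$. With $\epsilon_j$ now denoting the signs in $D_3$,
\[
W:=\sqrt N(Rx,Ry)=\sum_j\epsilon_jb_j,\qquad\|b_j\|_\infty\le L/\sqrt N .
\]
Let $\xi,\xi'$ be independent standard Gaussian vectors in $\R^N$, let $c_\pm=\sqrt{(1\pm\ip{x,y})/2}$, and put
\[
W''=(c_+\xi+c_-\xi',\ c_+\xi-c_-\xi').
\]
By the bounds on \eqref{eq:cov}, the covariance matrices of $\sum_jg_jb_j$ and $W''$ differ by at most $L^2/\sqrt N$ in each entry. Lemma~\ref{lem:lindeberg} shows that every $C\beta$-regular function $\Phi$ satisfies
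\begin{equation}\label{eq:compare}
\E\Phi(W)=\big(1+O(L^2N^{-1/6})\big)\E\Phi(W'').
\end{equation}

\smallskip
\emph{Smoothing.} Let $e$ and $e'$ range over the $2N$ vertices of the cross-polytope. For $X,Y\in\R^N$ and $s\in\R$, define
\begin{align*}
\gap_e(X)&=\min_{e'\ne e}\ip{X,e-e'}, & F_s(X,Y)&=\#\{e:\gap_e(X)\ge s,\ \gap_e(Y)\ge s\},\\
Z_{e,s}(X)&=1+\sum_{e'\ne e}\exp\big(\beta s-\beta\ip{X,e-e'}\big), & \Phi_s(X,Y)&=\sum_e\frac1{Z_{e,s}(X)Z_{e,s}(Y)} .
\end{align*}
The product $Z_{e,s}(X)Z_{e,s}(Y)$ is a positive combination of exponentials of linear forms whose coefficients have $\ell_1$ norm at most $4\beta$. It is therefore $4\beta$-regular. By the chain rule its reciprocal is $C\beta$-regular, and so is $\Phi_s$. Since $\beta\gamma=L^2$, we have $F_{s+\gamma}\le\Phi_s\le F_{s-\gamma}$ pointwise, up to negligible additive terms.

The indicator of $h(X)=h(Y)$ lies between $F_\gamma$ and $F_0$. Put $q(s)=\E F_s(W'')$ and apply \eqref{eq:compare} to $\Phi_{2\gamma}$ and $\Phi_{-\gamma}$. Up to factors $1+O(L^2N^{-1/6})$ and negligible terms, we obtain
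\begin{equation}\label{eq:sandwich}
q(3\gamma)\le p_R(x,y)\le q(-3\gamma).
\end{equation}

The same bounds hold for $p_V(x,y)$. Indeed, let $(o,o')$ be the Gram--Schmidt orthonormalization of $(\xi,\xi')$. Then $(c_+o+c_-o',\,c_+o-c_-o')$ is distributed as $(Vx,Vy)$. Except with negligible probability, $\xi$ and $\xi'$ have sup norm at most $L$, length $\sqrt N+O(L)$, and inner product $O(L\sqrt N)$. In that case $\sqrt N(o,o')$ is within $O(L^2/\sqrt N)=o(\gamma)$ of $(\xi,\xi')$ in sup norm.

\smallskip
\emph{The Gaussian case.} Shifting $\xi$ by $(6\gamma/c_+)e$ raises $\gap_e$ of both components of $W''$ by at least $6\gamma$. Since $c_+\ge\sqrt{\delta/2}$, this shift changes the Gaussian density by a factor $1+O_\delta(\gamma L)$ on the set where $|\ip{\xi,e}|\le L$. Summing over $e$ gives
\[
q(-3\gamma)\le\big(1+O_\delta(L^3N^{-1/6})\big)q(3\gamma)
\]
up to a negligible term.

It remains to absorb the negligible terms. Consider the event that $c_+\xi_0\ge8\sqrt L$ and that all other coordinates of $\xi$, and all coordinates of $\xi'$, are at most $2\sqrt L$ in modulus. It has probability at least $N^{-C/\delta}$, and on it $F_{3\gamma}(W'')\ge1$. Thus $q(3\gamma)\ge N^{-C/\delta}$, which dominates every negligible term. By \eqref{eq:sandwich}, $p_R/p_V=1+O_\delta(L^3N^{-1/6})$, and the theorem follows.
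\end{proof}

\section{Conclusion}

A product of six Hadamard transforms and seven random diagonal matrices has only $7N$ random parameters. Nevertheless it matches a Haar matrix, up to a small relative error, on all nonnegative polynomials of degree at most $N^c$. This settles the conjecture of Ji, Liu and Song. Six is the exact threshold for relative error, and three is the exact threshold for cross-polytope hashing. Pseudorandomness asks only for a small additive error, and we have not determined the least number of transforms that it requires.

\appendix
\section*{Appendix}
\setcounter{section}{1}
\setcounter{subsection}{0}
\setcounter{theorem}{0}

\subsection{Proof of Lemma~\ref{lem:lindeberg}}

(i) We replace $\epsilon_j$ by $g_j$ one index at a time. Condition on the sum $S$ of the other terms, and put $\varphi(s)=\Phi(S+sb_j)$ and $\kappa=B\|b_j\|_\infty\le1$. Then $|\varphi^{(l)}|\le\kappa^l\varphi$ for $l\le4$. The case $l=1$ gives
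\[
e^{-|s|}\varphi(0)\le\varphi(s)\le e^{|s|}\varphi(0).
\]
The first three moments of $\epsilon_j$ and $g_j$ agree, so Taylor's formula yields
\[
|\E\varphi(\epsilon_j)-\E\varphi(g_j)|\le\frac{\kappa^4}{24}\big(e+\E g_j^4e^{|g_j|}\big)\varphi(0).
\]
Both expectations on the left are at least $c\varphi(0)$. Hence each is at most $1+C\kappa^4$ times the other. These two inequalities survive averaging over $S$, and we multiply them over $j$.

(ii) Take $W'$ and $W''$ independent, with covariance matrices $\Sigma'$ and $\Sigma''$. Let $f(s)=\E\Phi(W_s)$, where $W_s=\sqrt s\,W'+\sqrt{1-s}\,W''$. Since $\Phi$ and its derivatives grow at most exponentially, Gaussian integration by parts gives
\[
|f'(s)|=\frac12\Big|\sum_{i,j}(\Sigma'-\Sigma'')_{ij}\E\partial_i\partial_j\Phi(W_s)\Big|\le\frac{B^2\theta}2f(s).
\]
Integrating $f'/f$ over $(0,1)$ completes the proof. \qed

\subsection{Optimality: polynomials}

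\begin{proposition}[Sharpness of Theorem~\ref{thm:main}]\label{prop:sharp}
Fix $r\ge1$ and let $N$ be large. In either model the following hold.
\begin{enumerate}
\item[(i)] There is a polynomial $P$ of degree four with $|\E P(U)-\E P(V)|\ge cN^{(5-r)/2}\E|P(V)|>0$.
\item[(ii)] There is a nonnegative polynomial $P$ of degree at most $Cr\sqrt N$ with $\E P(U)\ge N\E P(V)>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Take $k=4$, with $a=2$ in the complex model. Let $E$ be the space of functions $f$ on $\F_2^n$ with $f(0)=(Hf)(0)=0$. It has dimension $N-2$ and is preserved by $H$. For $f\in E$ and a pairing $\sigma$, let $\psi_{\sigma,f}(x)=f(u+v)$ if $x\sim\sigma$ with values $u,v$ on the two pairs, and let $\psi_{\sigma,f}(x)=0$ otherwise. This tensor is traceless. Contractions over a pair of $\sigma$ vanish because $(Hf)(0)=0$, and the others vanish because $f(0)=0$.

If $\partial_\sigma z=(d,d')$, then $H^{\otimes4}\psi_{\sigma,f}(z)=N^{-1/2}\mathbf 1_{\{d=d'\}}(Hf)(d)$. Restricting to $z\in\Omega$ gives
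\[
A\psi_{\sigma,f}=N^{-1/2}\sum_{\pi\ne\sigma}\psi_{\pi,Hf}.
\]
The map $f\mapsto\Psi_f=\sum_\sigma\psi_{\sigma,f}$ is a multiple of an isometry, since the summands have disjoint supports. We have $A\Psi_f=\nu N^{-1/2}\Psi_{Hf}$, where $\nu=2$ in the real model and $\nu=1$ in the complex model. Hence $\alpha_4^2\ge(N-2)N^{-r}$.

By Weyl's decomposition of traceless tensors and his dimension formula \cite{GW}, the space $\T$ is a sum of at most ten irreducible representations, each of dimension at least $cN^4$. These have level four, because their dimensions exceed $N^3$. The identity in \eqref{eq:plancherel} now gives $\|\phi_4\|_2^2\ge cN^{5-r}$. For $P=\overline{\phi_4}$, formula \eqref{eq:expansion} gives $\E P(U)-\E P(V)=\|\phi_4\|_2^2$, while $\E|P(V)|\le\|\phi_4\|_2$.

(ii) Let $u$ be the normalized indicator of a subspace of $\F_2^n$ of dimension $\lfloor n/2\rfloor$. Both $u$ and $Hu$ have at most $\sqrt{2N}$ nonzero coordinates. With probability at least $N^{-(r+1)\sqrt{2N}}$, every $D_j$ fixes $H^ju$, and then $Uu=H^ru$. Let $P(M)=|\ip{Mu,H^ru}|^{2m}$ with $m=\lceil6(r+1)\sqrt N\rceil$. The moments of a coordinate on the sphere give, for large $N$,
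\[
\E P(V)\le(2m/N)^m\le N^{-m/3}\le N^{-2(r+1)\sqrt N}.
\]
On the other hand, $\E P(U)\ge N^{-(r+1)\sqrt{2N}}$.
\end{proof}

\subsection{Optimality: hashing}

\begin{proposition}[Two transforms do not suffice]\label{prop:two}
In the real model let $R=HD_2HD_1$. Let $x=e_0$ and $y=\frac12e_0+\frac{\sqrt3}2e_a$, where $a\ne0$. Then $p_R(x,y)\le CN^{-1/2}$, whereas $p_V(x,y)=N^{-1/3+o(1)}$.
\end{proposition}

\begin{proof}
The second claim is \eqref{eq:ailrs} with $\tau=1$. For the first, let $X_i=N^{-1}\sum_j(-1)^{i\cdot j}\epsilon_j$, where $\epsilon_j$ are the signs in $D_2$. Then $Rx=\pm X$. The vector $Y=Ry$ has coordinates $Y_i=\pm\frac12X_i\pm\frac{\sqrt3}2X_{i+a}$, with signs that do not depend on $i$. Therefore
\[
Y_i^2-Y_{i+a}^2=-\tfrac12(X_i^2-X_{i+a}^2),
\]
and a collision at $\pm e_i$ forces $|X_i|=|X_{i+a}|=\|X\|_\infty$.

Split $X=X'+X''$ according to whether $a\cdot j$ is $0$ or $1$. Then $X_{i+a}=X'_i-X''_i$, so $\|X\|_\infty=\max_i(|X'_i|+|X''_i|)$, and a collision at $\pm e_i$ forces $X'_iX''_i=0$. If $X''_i=0$, then $\|X\|_\infty=\|X'\|_\infty$, and so $X''$ vanishes at the first index that maximizes $|X'|$. The vectors $X'$ and $X''$ are independent, and each coordinate of $NX''$ is a sum of $N/2$ independent signs. Hence this event has probability at most $CN^{-1/2}$. The case $X'_i=0$ is symmetric.
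\end{proof}

\end{document}
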